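\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\numberwithin{equation}{section}

\title[Soliton resolution without a priori bound]{Soliton resolution without a priori bound for the radial energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the asymptotic behaviour of all radial finite energy solutions of the focusing energy-critical wave equation in every dimension $N\geq4$, and of the quadratic wave equation in dimension $6$. No bound on the solution is assumed. A global solution is always bounded in the energy space, and therefore resolves into rescaled ground states and a free wave. A solution that blows up in finite time either has the analogous resolution, or its energy norm outside the backward light cone tends to infinity. Thus there is no grow-up in infinite time and no blow-up of mixed type. We also show that every non-stationary radial solution defined for all times emits radiation. For $N\geq5$, the resolution and the emission of radiation were known only for bounded solutions. The main step is a Liouville theorem for non-radiative solutions that may be singular at the origin and are bounded only on average in time.
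\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study radial solutions of
\begin{equation}\label{NLW}
\pa_t^2u-\Delta u=f(u),\qquad x\in\RR^N,\quad N\geq4,
\end{equation}
with $\vec u=(u,\pa_tu)$ in the energy space $\HH=\dot H^1(\RR^N)\times L^2(\RR^N)$. Throughout the paper, either
\begin{equation}\label{odd}
f(u)=|u|^{\frac4{N-2}}u,
\end{equation}
or
\begin{equation}\label{quad}
N=6\quad\text{and}\quad f(u)=u^2.
\end{equation}
The ground state and its rescalings are
$$W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-\frac{N-2}2},\qquad W_{(\lambda)}(x)=\lambda^{-\frac{N-2}2}W\Big(\frac x\lambda\Big).$$
Let $F(u)=\int_0^uf$. The energy $E(\vec u)=\int\frac12|\nabla_{t,x}u|^2-F(u)\,dx$ is conserved, but it does not control the norm of $\vec u$ in $\HH$.

\subsection{Background on the resolution of bounded solutions}

The soliton resolution conjecture says that a solution should eventually split into decoupled solitons and radiation. For radial solutions of \eqref{NLW} with maximal time of existence $T_+$, it is known under the hypothesis
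\begin{equation}\label{bounded}
\limsup_{t\to T_+}\|\vec u(t)\|_{\HH}<\infty.
\end{equation}
Duyckaerts, Kenig and Merle proved it in odd dimensions \cite{DKM13,DKM23} and, with Martel, in dimension $4$ \cite{DKMM}. Collot, Duyckaerts, Kenig and Merle \cite{CDKM} treated both nonlinearities in dimension $6$. They also proved that a bounded, non-stationary radial solution defined on $\RR$ must radiate. These works use channels of energy. Jendrej and Lawrie \cite{JL} then covered \eqref{odd} for all $N\geq4$ by a no-return argument, and excluded elastic collisions of pure multisolitons.

Without symmetry, and still under \eqref{bounded}, the resolution along a sequence of times is proved in \cite{DJKM} for $N=3,4,5$. For $N=3$, Chen, Holmer and Shen \cite{CHS} recently obtained it for bounded global solutions along a subsequence of any sequence of times, and reduced a continuous version to an elliptic question.

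\subsection{Background on the boundedness hypothesis}

Hypothesis \eqref{bounded} fails for type I blow-up solutions, whose norm tends to infinity in finite time. It leaves aside two other scenarios:

\smallskip
-- \emph{grow-up}: $T_+=\infty$ and $\vec u$ is unbounded in $\HH$;

-- \emph{mixed blow-up}: $T_+<\infty$, and $\vec u$ is bounded along one sequence of times tending to $T_+$ but not along another.
\smallskip

For radial solutions in dimension $3$, both are excluded in \cite{DKM13}. In dimension $4$, a radial solution that is bounded along a sequence of times is bounded; see \cite{DKMM} and the comments in the introduction of \cite{CDKMb}. These results rest on the fact that a solution which does not radiate outside a single wave cone is stationary there. That fact is false for $N\geq5$ \cite{CDKMb}. To our knowledge, neither scenario had been excluded in any dimension $N\geq 5$.

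\subsection{Main results and ideas of proofs}

We remove the boundedness hypothesis from both theorems of \cite{CDKM}, and we do so in all dimensions $N\geq4$.

\begin{theorem}[Rigidity without a priori bound]\label{T:rigidity}
Let $u$ be a radial solution of \eqref{NLW} that is defined for all $t\in\RR$ and is not stationary. Then there are $R_0,\eta_0>0$ and $t_0\in\RR$ such that
$$\int_{|x|>R_0+|t-t_0|}|\nabla_{t,x}u(t,x)|^2dx\geq\eta_0$$
either for every $t>t_0$ or for every $t<t_0$.
\end{theorem}

\begin{theorem}[Classification of all radial solutions]\label{T:main}
Let $u$ be any radial solution of \eqref{NLW}. Exactly one of the following holds.
\begin{enumerate}
\item \emph{Type I blow-up.} $T_+<\infty$ and
\begin{equation}\label{typeI}
\lim_{t\to T_+}\int_{|x|>T_+-t}|\nabla_{t,x}u(t,x)|^2dx=+\infty.
\end{equation}
\item \emph{Type II blow-up.} $T_+<\infty$, and there are $(v_0,v_1)\in\HH$, an integer $J\geq1$, signs $\iota_j\in\{\pm1\}$ and scales $0<\lambda_J(t)\ll\dots\ll\lambda_1(t)\ll T_+-t$ such that
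$$\lim_{t\to T_+}\Big\|\vec u(t)-(v_0,v_1)-\sum_{j=1}^J\big(\iota_jW_{(\lambda_j(t))},0\big)\Big\|_{\HH}=0.$$
\item \emph{Global solution.} $T_+=\infty$, and there are a finite energy solution $v_L$ of $\pa_t^2v_L=\Delta v_L$, an integer $J\geq0$, signs $\iota_j\in\{\pm1\}$ and scales $0<\lambda_J(t)\ll\dots\ll\lambda_1(t)\ll t$ such that
$$\lim_{t\to\infty}\Big\|\vec u(t)-\vec v_L(t)-\sum_{j=1}^J\big(\iota_jW_{(\lambda_j(t))},0\big)\Big\|_{\HH}=0.$$
\end{enumerate}
For the nonlinearity \eqref{quad}, all the signs equal $+1$.
\end{theorem}

\begin{remark}
What we prove is that \eqref{bounded} holds unless we are in case (1). The decompositions then follow from \cite{CDKM,JL}, which we use only at that last step. Note that \eqref{typeI} says more than the absence of mixed blow-up: a bound \emph{outside} the backward light cone, along one sequence of times, already implies \eqref{bounded}.
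\end{remark}

\begin{remark}
In case (3), the decoupling of the energy and the identity $\|\nabla W\|_{L^2}^2=NE(W,0)$ give
$$\lim_{t\to\infty}\|\vec u(t)\|_{\HH}^2=2E(\vec u)+(N-2)JE(W,0)\leq NE(\vec u).$$
This bound thus holds for every radial global solution. It is an equality for $u=W$.
\end{remark}

The proof has three steps. First, integration along characteristics shows that no energy remains in the self-similar region. This requires no information near $x=0$.

Next, we call a point $(t,r)$ \emph{good} if, roughly, the energy is coercive on the annulus $\{r<|x|<2r\}$ at time $t$. Every point of a stationary solution is good. If all points inside the cone are good, conservation of energy gives \eqref{bounded}. Otherwise we rescale around an outermost bad point. The good region around it bounds the inner energy from above, and a concavity argument turns this into a bound on the norm averaged in time. The rescaled solutions then converge, away from $x=0$, to a solution which emits no radiation.

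Finally, a Liouville theorem shows that this limit is stationary. The chosen point was therefore good, a contradiction.

\subsection{Novelties and relation to earlier methods}

The main new ingredient is the Liouville theorem, Proposition \ref{P:liouville}. The solutions it covers are not known to be close to a multisoliton at any time, so the modulation analysis of \cite{DKM23,CDKM,JL} is not available. We use instead the Lyapunov functional in self-similar variables, due to Merle and Zaag \cite{MZ} and, in the critical case, to Kenig and Merle \cite{KM}. We write it in a forward and in a backward cone and add the two inequalities, so that the terms of first order cancel. A two-ended energy comparison that forces stationarity appears earlier in \cite{CHS}, for bounded solutions in dimension $3$.

The difficulty here is the error created by the tail of the solution at infinity, in particular by the resonance of even dimensions studied in \cite{CDKM,CDKMb}. We show that a slowly decaying tail is asymptotically a homogeneous linear wave. That wave is too singular at the origin to be compatible with the dissipation of the functional. No channel of energy estimate and no spectral information on $W$ is needed.

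Several other tools are borrowed. The reduction to non-radiative solutions is the strategy of \cite{DKM13,DKM23}. The concavity argument is Levine's \cite{Le}, localized as in \cite{KM,DKM13}. The treatment of the self-similar region adapts a wave map argument \cite{CTZ,STZ}, which was applied to bounded solutions of \eqref{NLW} in \cite{CKLS,JK}. The choice of the bad point is in the spirit of the doubling lemma of \cite{PQS}, and our envelopes are a spatial version of the frequency envelopes of \cite{Tao}.

\section{Preliminaries}

\subsection{Notations and local well-posedness}

Set
$$a=\frac{N-2}2\geq1,\qquad p=\frac{N+2}{N-2}\leq3,\qquad\alpha=\frac{p-1}4=\frac1{N-2},\qquad\kappa=a^2-\frac14.$$
To a radial function $u$ we associate $\psi=r^au$ and $w=r^{1/2}\psi$, where $r=|x|$. Let $P(\psi)=\frac{a^2}2\psi^2-F(\psi)$. For $r>0$, equation \eqref{NLW} is equivalent to each of
\begin{gather}
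\label{eqpsi}\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{P'(\psi)}{r^2}=0,\\
\label{eqw}w_{tt}-w_{rr}=h,\qquad h:=r^{-3/2}\big(f(\psi)-\kappa\psi\big).
\end{gather}
The scaling of the equation acts by $\psi\mapsto\psi(\lambda t,\lambda r)$. We use the densities
$$n=r(\psi_t^2+\psi_r^2)+\frac{\psi^2}r,\qquad e=\frac r2(\psi_t^2+\psi_r^2)+\frac{P(\psi)}r,\qquad m=r\psi_t\psi_r.$$
They are integrated against $dr$. In double integrals, the outer variable is $t$. We have $n\approx w_t^2+w_r^2+\psi^2/r$ and $E(\vec u)=|\mathbb S^{N-1}|\int_0^\infty e$. By the Hardy and Cauchy--Schwarz inequalities, uniformly in $R>0$,
\begin{equation}\label{sobolev}
\int_R^\infty n\approx\int_{|x|>R}|\nabla_{t,x}u|^2dx,\qquad\psi(t,R)^2\leq\int_R^\infty n,\qquad\sup_{[R,2R]}\psi^2\lesssim\int_R^{2R}n.
\end{equation}
We fix $\delta_0\in(0,1)$ such that
\begin{equation}\label{coercive}
e\geq n/4\quad\text{wherever }|\psi|\leq\delta_0.
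\end{equation}
We also fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

We use the standard Cauchy theory; see \cite{KM,BCLPZ}, and \cite{CDKM} for \eqref{quad}. Data in $\HH$ give a unique maximal solution, with $\vec u$ continuous in $\HH$ and constant energy. Small data give global solutions that stay small in $\HH$. Moreover, continuous solutions of the one-dimensional equation \eqref{eqw} with locally finite energy are determined by their data in characteristic triangles contained in $\{r>0\}$. Truncating the data, we see that for a solution on $[0,\infty)$,
\begin{equation}\label{far}
\lim_{R\to\infty}\ \sup_{t\geq0}\int_{t+R}^\infty n(t)=0.
\end{equation}

By \eqref{eqw}, if $S\geq0$ and the solution is defined at times $t$ and $t\pm S$, then for almost every $r>0$,
\begin{equation}\label{char}
(w_r\mp w_t)(t,r)=(w_r\mp w_t)(t\pm S,r+S)+\int_0^Sh(t\pm s,r+s)\,ds.
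\end{equation}
The curves $s\mapsto(t\pm s,r+s)$, $s\geq0$, will be called the \emph{outgoing rays} from $(t,r)$.

The one deep result that we quote is the following.

\begin{theorem}[{\cite[Theorem 1]{JL} for \eqref{odd}, \cite[Theorem 1.2]{CDKM} for \eqref{quad}}]\label{T:known}
A radial solution of \eqref{NLW} that satisfies \eqref{bounded} is in case \textup{(2)} or case \textup{(3)} of Theorem \ref{T:main}.
\end{theorem}

\subsection{Conservation laws and a monotonicity formula}

Let
$$b=\frac{r^2}2(\psi_t^2+\psi_r^2)-P(\psi),\qquad q=4(1+\alpha)r\psi_t^2+4\alpha\Big(r\psi_r^2+a^2\frac{\psi^2}r\Big)\geq4\alpha n.$$
From \eqref{eqpsi} and $\psi f(\psi)=(p+1)F(\psi)$ we obtain
\begin{gather}
\label{laws}\pa_te=\pa_rm,\qquad\pa_t(rm)=\pa_rb-r\psi_t^2,\\
\label{virial}\pa_t(2r\psi\psi_t)=\pa_r(2r\psi\psi_r)+q-2(p+1)e.
\end{gather}
By mollification, these identities hold in the sense of distributions in $\{r>0\}$.

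For a solution of \eqref{NLW}, they can be integrated against smooth weights $\varphi(t,r)$ with no boundary term at $r=0$. Indeed, $|b|+|r\psi\psi_r|\lesssim rn$ locally in time, so a cut-off at $r\approx\delta$ costs $O(\int_0^{2\delta}n)$. For the first identity, this argument applies to $\varphi-\varphi(t,0)$, and conservation of energy handles $\varphi(t,0)$.

For $R\in\RR$ and $t>-R$, put
$$\tau=t+R,\qquad\ell=\sqrt{\tau^2-r^2},\qquad S_R\psi=\tau\psi_t+r\psi_r.$$
Since $re+b=r^2(\psi_t^2+\psi_r^2)$, the identities \eqref{laws} give, for $r<\tau$,
\begin{gather*}
\pa_t\Big(\frac{\tau e+rm}\ell\Big)-\pa_r\Big(\frac{\tau m+b}\ell\Big)=-\frac{r(S_R\psi)^2}{\ell^3},\\
r(\tau e+rm)+\tau(\tau m+b)=r\,S_R\psi\,(r\psi_t+\tau\psi_r).
\end{gather*}
Let $\chi(y)=\phi(4y)$, and define
\begin{align*}
\LL_R(t)&=\int_0^\infty\Big(\chi\Big(\frac r\tau\Big)\frac{\tau e+rm}\ell-e\Big)dr,\qquad
\DD_R(t)=\int_0^\infty\chi\Big(\frac r\tau\Big)\frac{r(S_R\psi)^2}{\ell^3}dr,\\
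\BB_R(t)&=-\int_0^\infty\chi'\Big(\frac r\tau\Big)\frac{r\,S_R\psi\,(r\psi_t+\tau\psi_r)}{\tau^2\ell}dr.
\end{align*}
Then every radial solution of \eqref{NLW} satisfies
\begin{equation}\label{mono}
\LL_R'=-\DD_R+\BB_R.
\end{equation}
We have subtracted the energy in the definition of $\LL_R$. As a result, for $r\leq\tau/4$ its integrand is
\begin{equation}\label{nearaxis}
\Big(\frac\tau\ell-1\Big)e+\frac r\ell m=O\Big(\frac{r^2}{\tau^2}|e|+\frac r\tau|m|\Big),
\end{equation}
so that $\LL_R$ is insensitive to concentration at $r=0$.

\section{Non-radiative solutions}

This section is about the objects that will arise as limits of rescaled solutions. We write $\check\psi(t,r)=\psi(-t,r)$.

\begin{definition}\label{D:state}
A function $\psi\in C^1(\RR\times(0,\infty))$ is a \emph{non-radiative state} if it has the following three properties.
\begin{itemize}
\item[(N1)] It is bounded on $\{r\geq3+|t|/2\}$, and for all $(t,r)$ and both signs,
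\begin{equation}\label{NR}
(w_r\mp w_t)(t,r)=\int_0^\infty h(t\pm s,r+s)\,ds.
\end{equation}
\item[(N2)] There is $A$ such that $\int_{-R}^R\int_0^\infty n\leq AR$ for all $R\geq1$.
\item[(N3)] For every $R\in\RR$, both $\psi$ and $\check\psi$ satisfy $\LL_R'\leq-\DD_R+\BB_R$ in the sense of distributions on $(-R,\infty)$.
\end{itemize}
\end{definition}

Note that \eqref{NR} implies \eqref{eqw}. The three terms in (N3) are locally integrable, by (N1), (N2), \eqref{nearaxis} and Lemma \ref{L:axis}.

\begin{proposition}[Liouville theorem]\label{P:liouville}
If $\psi$ is a non-radiative state, then $\psi=0$ or $\psi=\pm r^aW_{(\lambda)}$ for some $\lambda>0$. In the case \eqref{quad}, the sign is $+$.
\end{proposition}

For $K\geq1$, let $\Sigma_K=\{r>0,\ |t|\leq Kr\}$. This set contains the outgoing rays from each of its points.

\subsection{The linear problem}

Let $\VV$ be the space of functions $\Psi\in C^1(\RR\times(0,\infty))$ such that
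$$|\Psi|\leq C_K\max(r^{-3/4},r^{1/4})\quad\text{on }\Sigma_K,\text{ for every }K\geq1,$$
and such that \eqref{NR} holds with $w=r^{1/2}\Psi$ and $h=-\kappa r^{-3/2}\Psi$. Put
$$k=\lfloor a\rfloor\geq1,\qquad d=k-a\in\{0,-\tfrac12\}.$$
The next lemma is an elementary variant of the classification of non-radiative linear waves; see \cite{KLLS,DKMM,CDKMb}.

\begin{lemma}\label{L:linear}
Every nonzero $\Psi\in\VV$ has the form $\Psi=\sum_{i=0}^kc_it^ir^{d-i}$, with $c_k\neq0$ and $(c_0,c_1)\neq(0,0)$.
\end{lemma}

\begin{proof}
Subtracting the two identities \eqref{NR} shows that $\Psi_t$ obeys the same bounds as $\Psi$ with an extra factor $r^{-1}$. We may therefore differentiate \eqref{NR} in $t$. By induction, $\pa_t^i\Psi$ is $C^1$, satisfies the linear identities \eqref{NR}, and
\begin{equation}\label{derivatives}
|\pa_t^i\Psi|\leq C_{K,i}\,r^{-i}\max(r^{-3/4},r^{1/4})\quad\text{on }\Sigma_K.
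\end{equation}
Let $i\geq1$, $\nu=i-3/4$ and $z=r^{1/2}\pa_t^i\Psi$. For $r_0>0$, the supremum $Z$ of $r^\nu|z|$ on $\Sigma_K\cap\{r\geq r_0\}$ is finite. Adding the two identities gives $|z_r|\leq\kappa Zr^{-\nu-1}/(\nu+1)$ on this set. Integrating from $r=\infty$, we get $Z\leq\kappa Z/(\nu(\nu+1))$. So $Z=0$ once $\nu(\nu+1)>\kappa$, whatever $K$ and $r_0$.

Hence $\Psi=\sum_{i=0}^lt^i\Psi_i(r)$ for some $l$, with $\Psi_l\not\equiv0$. The equation gives $\Psi_l''+r^{-1}\Psi_l'=a^2r^{-2}\Psi_l$, so $\Psi_l=cr^{-a}+c'r^a$. By \eqref{derivatives} with $i=l$, we have $c'=0$ and $-3/4\leq l-a\leq1/4$, that is, $l=k$.

Thus every nonzero element of $\VV$ has degree exactly $k$ in $t$. For $\lambda>0$, the function $\Psi-\lambda^{-d}\Psi(\lambda t,\lambda r)$ belongs to $\VV$ and has smaller degree, so it vanishes. Therefore $\Psi_i=c_ir^{d-i}$. Finally, the equation gives $(i+2)(i+1)c_{i+2}=((d-i)^2-a^2)c_i$, so $c_0$ and $c_1$ cannot both vanish.
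\end{proof}

\subsection{Behaviour at infinity}

Fix a non-radiative state $\psi$, and let $\sigma(r)=\max_{|t|\leq r}|\psi(t,r)|$. A function $\gamma:[1,\infty)\to(0,\infty)$ is an \emph{envelope} if
$$\sigma\leq\gamma,\qquad\lim_{r\to\infty}\gamma(r)=0,\qquad r^{3/4}\gamma\text{ is nondecreasing},\qquad r^{-1/4}\gamma\text{ is nonincreasing}.$$

\begin{lemma}\label{L:decay}
We have $\sigma(r)\to0$ as $r\to\infty$. If $\gamma$ is an envelope and $K\geq1$, there are $C_K$ and $r_K\geq1$ such that
\begin{equation}\label{decay}
|\psi|+r|\psi_t|+r|\psi_r|\leq C_K\gamma(r)\quad\text{on }\Sigma_K\cap\{r\geq r_K\}.
\end{equation}
\end{lemma}

\begin{proof}
For $B\geq0$, let $\Omega_B=\{r\geq1,\ |t|\leq r+B\}$. This set contains the outgoing rays from its points. By (N1) and continuity, $\psi$ is bounded on it. So \eqref{NR} gives $|\psi_t|\leq C_B/r$ on $\Omega_B$.

By (N2), $\int_0^\infty n$ is finite at some time. Given $\delta>0$, comparison with a small solution of \eqref{NLW}, as in \eqref{far}, gives $R_\delta$ such that $|\psi|\leq\delta$ for $r\geq R_\delta+|t|$. Hence $\sigma(r)\leq\delta+CR_\delta/r$ for large $r$, and $\sigma\to0$.

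Let $\bar\gamma=\sup_{r\geq r_K}\gamma(r)$, where $r_K$ is to be chosen. For $1\leq z\leq K$, let $\mu(z)$ be the supremum of $\bar\gamma|\psi|/\gamma(r)$ on $\Omega_B\cap\Sigma_z\cap\{r\geq r_K\}$. The function $\mu$ is bounded, because $|\psi|\leq\sigma(r)+BC_B/r$ on $\Omega_B$ and $\gamma\gtrsim r^{-3/4}$. Since $\int_r^\infty s^{-3/2}\gamma(s)ds\leq4r^{-1/2}\gamma(r)$, \eqref{NR} shows that on the same set
$$r|\psi_t|\leq C\big(\mu(z)+\mu(z)^p\big)\gamma(r)/\bar\gamma,$$
where $C$ depends only on $N$. Integrating in $t$ from $|t|=r$, we obtain
$$\mu(z)\leq\bar\gamma+C\int_1^z(\mu+\mu^p).$$
If $r_K$ is large, independently of $B$, Lemma \ref{L:gronwall} gives $\mu(K)\leq C_K\bar\gamma$. Letting $B\to\infty$ proves the bound on $\psi$. The bounds on the derivatives follow from \eqref{NR}.
\end{proof}

We say that the tail of $\psi$ is \emph{fast} if $r^{3/4}\sigma(r)$ is bounded on $[1,\infty)$, and \emph{slow} otherwise. In the fast case we use the envelope $\gamma=Cr^{-3/4}$. In the slow case we use the one given by the next lemma.

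\begin{lemma}\label{L:slow}
If the tail is slow, there is an envelope $\gamma$, depending only on $\sigma$, with the following properties. Every sequence $R_j\to\infty$ has a subsequence along which $\psi(R_jt,R_jr)/\gamma(R_j)$ converges in $C^1_{\rm loc}(\RR\times(0,\infty))$ to a nonzero element of $\VV$. Moreover, $\gamma(2R)/\gamma(R)\to2^d$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\beta(x)=\min(x^{3/4},x^{-1/4})$, so that $\beta(xy)\geq\beta(x)\beta(y)$. Since $\sigma$ is continuous and tends to $0$, the formula
$$\gamma(R)=\max_{r\geq1}\sigma(r)\beta(r/R)$$
defines an envelope. Let $R_j\to\infty$. By \eqref{decay} and Ascoli's theorem, a subsequence of $\psi(R_jt,R_jr)/\gamma(R_j)$ converges locally uniformly. These functions are bounded by $C_K\max(r^{-3/4},r^{1/4})$ on $\Sigma_K\cap\{R_jr\geq r_K\}$, and $\gamma(R_j)\to0$. Dominated convergence in \eqref{NR} then shows that the convergence holds in $C^1_{\rm loc}$ and that the limit belongs to $\VV$.

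We show that the limit is not zero. Let $\rho_j$ attain the maximum defining $\gamma(R_j)$. Then
$$\rho_j^{3/4}\sigma(\rho_j)\geq R_j^{3/4}\gamma(R_j)\geq\max_{1\leq r\leq R_j}r^{3/4}\sigma(r)\longrightarrow\infty,$$
so $\rho_j\to\infty$. Also
$$\sigma(\rho_j)\beta(\rho_j/R_j)=\gamma(R_j)\geq\gamma(\rho_j)\beta(\rho_j/R_j),$$
so $\sigma(\rho_j)=\gamma(\rho_j)$. Every limit $\Psi$ at the scales $\rho_j$ therefore satisfies $\max_{|t|\leq1}|\Psi(t,1)|=1$. By Lemma \ref{L:linear}, $\sigma(\lambda\rho_j)/\sigma(\rho_j)\to\lambda^d$ for all $\lambda>0$.

For fixed $\lambda$ and large $j$, the quotient $\sigma(\lambda\rho_j)\beta(\lambda\rho_j/R_j)/\gamma(R_j)$ is at most $1$. If $R_j\geq\lambda\rho_j$ along a subsequence for some $\lambda>1$, this quotient tends to $\lambda^{d+3/4}>1$. If $R_j\leq\lambda\rho_j$ along a subsequence for some $\lambda<1$, it tends to $\lambda^{d-1/4}>1$. Both are impossible, so $\rho_j/R_j\to1$.

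The limits at the scales $R_j$ and $\rho_j$ are thus the same. In particular they are nonzero, and $\sigma(R)/\gamma(R)\to1$ as $R\to\infty$. The last assertion follows from the homogeneity of the limits.
\end{proof}

\subsection{Proof of the Liouville theorem}

\begin{proof}[Proof of Proposition \ref{P:liouville}]
Let $I(R)=\int_R^\infty\gamma(r)^2\frac{dr}r$. Below, $R$ is large and the constants do not depend on $R$. The function $\check\psi$ is a non-radiative state with the same envelope, so every estimate applies to it as well.

\medskip\noindent\textbf{Step 1.} \emph{The tail.} We claim that
\begin{gather}
\label{tail}I(R)\leq C\gamma(R)^2+C\int_R^\infty e(t)\qquad\text{for }|t|\leq1,\\
\label{boundary}\int_{-1}^\infty|\BB_R|\,dt\leq C\gamma(R)^2+o(I(R))\qquad\text{as }R\to\infty.
\end{gather}
Note that \eqref{tail} and (N2) imply $I(R)<\infty$.

By \eqref{coercive}, $e\geq n/4$ for $|t|\leq1$ and large $r$. In the fast case, $I(R)=\frac23\gamma(R)^2$, and \eqref{tail} follows. In the slow case, Lemma \ref{L:slow} and the property $(c_0,c_1)\neq(0,0)$ give $r\,n(t,r)\gtrsim\gamma(r)^2$ for $|t|\leq1$ and large $r$. This again proves \eqref{tail}.

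For $t\geq-1$, the integrand of $\BB_R$ is supported in $\{\tau/4\leq r\leq\tau/2\}$, which lies in $\Sigma_4$. By \eqref{decay},
$$|\BB_R(t)|\lesssim\frac{\gamma(\tau)}\tau\sup_{\tau/4\leq r\leq\tau/2}|S_R\psi|\lesssim\frac{\gamma(\tau)^2}\tau.$$
In the fast case, and in the slow case with $d=-1/2$, we have $I(R)\lesssim\gamma(R)^2$, and \eqref{boundary} follows. In the slow case with $d=0$, the elements of $\VV$ are homogeneous of degree $0$. By Lemma \ref{L:slow}, $t\psi_t+r\psi_r=o(\gamma(r))$ as $r\to\infty$, uniformly in $\Sigma_4$. Since $S_R\psi=t\psi_t+r\psi_r+R\psi_t$, we get
$$|\BB_R(t)|\lesssim\Big(o(1)+\frac R\tau\Big)\frac{\gamma(\tau)^2}\tau.$$
This gives \eqref{boundary}, because $\gamma(\tau)\lesssim\gamma(R)(\tau/R)^{1/4}$.

\medskip\noindent\textbf{Step 2.} \emph{Large times.} Fix $R$, and let $0<\delta\leq1/4$. For $T$ large and $T\leq t\leq2T$, split the integral defining $\LL_R(t)$ at $r=\delta T$. For the inner part we use \eqref{nearaxis}, (N2) and Lemma \ref{L:axis}. For the outer part we use \eqref{decay} with $K=2/\delta$. This yields
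$$\frac1T\int_T^{2T}|\LL_R|\,dt\leq C\delta^{2/3}+C_\delta I(\delta T).$$
Hence the left-hand side tends to $0$ as $T\to\infty$. By (N3), $\LL_R+\int_0^t(\DD_R-\BB_R)$ agrees almost everywhere with a nonincreasing function. Consequently, for almost every $t\in(-1,1)$,
\begin{equation}\label{onesided}
\int_t^\infty\DD_R\leq\LL_R(t)+\int_{-1}^\infty|\BB_R|.
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{Adding the two cones.} Denote by $\check\LL_R$ and $\check\DD_R$ the quantities associated with $\check\psi$. Let $|t|\leq1$, $\tau_\pm=R\pm t$ and $\ell_\pm=(\tau_\pm^2-r^2)^{1/2}$. For $r\leq R/8$, the integrand of $\LL_R(t)+\check\LL_R(-t)$ is
$$\Big(\frac{\tau_+}{\ell_+}+\frac{\tau_-}{\ell_-}-2\Big)e+\Big(\frac1{\ell_+}-\frac1{\ell_-}\Big)rm=O\Big(\frac{r^2|e|+r|m|}{R^2}\Big).$$
We use Lemma \ref{L:axis} for $r\leq r_1$, and \eqref{decay} with $K=1$ for $r\geq r_1$. The integral over $\{|t|\leq1,\ r\leq R/8\}$ is then at most
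$$\frac C{R^2}\Big(1+\int_1^Rr\gamma(r)^2dr\Big)\lesssim\gamma(R)^2,$$
since $\gamma(r)\leq\gamma(R)(R/r)^{3/4}$ for $r\leq R$. By \eqref{decay}, the region $R/8\leq r\leq R$ also contributes $O(\gamma(R)^2)$. For $r\geq R$ the integrand equals $-2e$. By \eqref{tail}, there is therefore $c>0$ such that
$$\int_{-1}^1\big(\LL_R(t)+\check\LL_R(-t)\big)dt\leq C\gamma(R)^2-cI(R).$$
We add \eqref{onesided} for $\psi$ at time $t$ and for $\check\psi$ at time $-t$, and integrate in $t$. The term $-cI(R)$ absorbs the term $o(I(R))$ of \eqref{boundary}, and we obtain
\begin{equation}\label{dissipation}
\int_{-1}^1\Big(\int_t^\infty\DD_R+\int_{-t}^\infty\check\DD_R\Big)dt\leq C\gamma(R)^2.
\end{equation}

\medskip\noindent\textbf{Step 4.} \emph{The tail is not slow.} Suppose it is, and let $\Psi\neq0$ be a limit given by Lemma \ref{L:slow}. By \eqref{dissipation}, $\int_R^{2R}\DD_R\leq C\gamma(R)^2$. Rescaling and using Fatou's lemma, we find
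$$\int_1^2\int_0^{1/2}(S_1\Psi)^2\,r\,dr\,dt<\infty.$$
On the other hand, by Lemma \ref{L:linear},
$$S_1\Psi=d\,\Psi+\Psi_t=c_k\big(d\,t^k+kt^{k-1}\big)r^{-a}+O(r^{1-a})\qquad\text{as }r\to0.$$
Since $c_k\neq0$, $k\geq1$ and $a\geq1$, the integral diverges. This is a contradiction.

\medskip\noindent\textbf{Step 5.} \emph{Conclusion.} The tail is fast, so $R\gamma(R)^2\to0$. As $R\to\infty$, the integrand of $R\DD_R$ converges pointwise to $r\psi_t^2$. Multiplying \eqref{dissipation} by $R$ and using Fatou's lemma, we get $\psi_t\equiv0$.

So $\psi$ is a stationary solution of \eqref{eqpsi} with $\int_0^\infty n<\infty$. It is bounded, and the first integral $\frac12(r\psi_r)^2-P(\psi)$ vanishes. In the phase plane $(\psi,r\psi_r)$, the bounded orbits on this level set are the origin, the orbit of $r^aW$ and, in the case \eqref{odd} only, the orbit of $-r^aW$.
\end{proof}

\section{Proof of the soliton resolution}

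\subsection{Setting of the proof}

Let $u$ be a radial solution that is not in case (1) of Theorem \ref{T:main}. After translating time, and reversing it in the blow-up case, we are in one of two situations:
\begin{itemize}
\item[(G)] $u$ is defined on $[0,\infty)$, and we set $t_*=\infty$;
\item[(B)] $u$ is defined on some interval $(0,T_0]$, $\liminf_{t\to0}\int_t^\infty n(t)<\infty$, and we set $t_*=0$.
\end{itemize}
By Theorem \ref{T:known}, it suffices to prove
\begin{equation}\label{goal}
\limsup_{t\to t_*}\int_0^\infty n(t)<\infty.
\end{equation}

\subsection{The self-similar region}

\begin{proposition}\label{P:selfsimilar}
For every $\lambda\in(0,1/2)$,
\begin{equation}\label{ss1}
\lim_{t\to t_*}\int_{\lambda t}^{t/2}n(t)=0.
\end{equation}
Moreover, there is $C$ such that, for $t$ close to $t_*$,
\begin{equation}\label{ss2}
\int_{t/2}^\infty\Big(e-\frac n4\Big)(t)\geq-C.
\end{equation}
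\end{proposition}

We need two lemmas. The first propagates smallness from the light cone towards the inside.

\begin{lemma}\label{L:inward}
For $K\geq2$ there are $\eps_K,C_K>0$ with the following property. Let $0<r_0<t_0\leq\infty$, $0<\eta_0<\infty$, $0<\eps\leq\eps_K$, and
$$\Omega=\{(t,r)\in\RR^2:\ r_0\leq r\leq t\leq Kr,\ t-r\leq\eta_0,\ t\leq t_0\}.$$
Consider a radial solution for which $\psi$ is bounded on $\Omega$, and $|\psi|\leq\eps$ on $\Omega\cap\{t=r\}$. Assume that in $\Omega$,
$$(w_r-w_t)(t,r)=G(t-r)+\int_0^{t_0-t}h(t+s,r+s)\,ds,\qquad\|G\|_{L^2(0,\eta_0)}\leq\eps.$$
Then $|\psi|\leq C_K\eps$ and $|w_r-w_t|\leq|G(t-r)|+C_K\eps r^{-1/2}$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $\mu(z)$ be the supremum of $|\psi|$ on $\Omega\cap\{t\leq zr\}$. The ratio $t/r$ does not increase along the ray $(t+s,r+s)$, so
\begin{equation}\label{outgoing}
|w_r-w_t|\leq|G(t-r)|+Cr^{-1/2}(\mu+\mu^p)(t/r).
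\end{equation}
Given $(t,r)\in\Omega$, the segment $(t-s,r+s)$, $0\leq s\leq(t-r)/2$, stays in $\Omega$ and ends on the light cone. Along it, the derivative of $w$ is $w_r-w_t$, and $z=(t-s)/(r+s)$ satisfies $|dz/ds|\geq2/(Kr)$. Integrating \eqref{outgoing}, we get
$$|w(t,r)|\leq2(Kr)^{1/2}\eps+CKr^{1/2}\int_1^{t/r}(\mu+\mu^p)\,dz.$$
This holds almost everywhere in $\Omega$, hence everywhere by continuity. Thus $\mu(z)\leq2K^{1/2}\eps+CK\int_1^z(\mu+\mu^p)$. Lemma \ref{L:gronwall} and \eqref{outgoing} give the result.
\end{proof}

The second lemma constructs the radiation field of a global solution without assuming that the solution is bounded.

\begin{lemma}\label{L:radiation}
In situation \textup{(G)}, for every $B>0$,
\begin{equation}\label{strip}
\lim_{t\to\infty}\ \sup_{r\geq t-B}|\psi(t,r)|=0.
\end{equation}
Moreover, as $t\to\infty$, the function $\eta\mapsto(w_r-w_t)(t,t-\eta)$ converges in $L^2_{\rm loc}(\RR)$ to some $G\in L^2(\RR)$, and
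\begin{equation}\label{field}
(w_r-w_t)(t,r)=G(t-r)+\int_0^\infty h(t+s,r+s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show, as in \cite[Proposition 3.4]{DKM13}, that
\begin{equation}\label{liminf}
\liminf_{t\to\infty}\int_0^\infty n(t)<\infty.
\end{equation}
By \eqref{far}, choose $R\geq1$ with $\int_{t+R}^\infty n\leq1$ for all $t\geq0$. Let $\varphi=\phi(r/(t+R))$, and set
$$y=\int\varphi\,r\psi^2,\qquad z=2\int\varphi\,r\psi\psi_t.$$
By \eqref{virial} and conservation of energy, $y'=z+O(t)$ and $z'=\int\varphi q+O(1)$ for large $t$.

If \eqref{liminf} fails, then $\int\varphi q\to\infty$. Hence $z/t\to\infty$, $y'\sim z$ and $z'\sim\int\varphi q$. By Cauchy--Schwarz, $\int\varphi q\geq(1+\alpha)z^2/y$. For large $t$ we thus have $z'/z\geq(1+\alpha/2)y'/y$, and so $y'\gtrsim y^{1+\alpha/2}$. Then $y$ blows up in finite time, which is absurd.

\medskip\noindent\textbf{Step 2.} We prove \eqref{strip}. Let $0<\eps<1/4$, and choose $R$ such that $|\psi|\leq\eps$ for $r\geq t+R$. Take a large time $t_1$ from a sequence along which $\int_0^\infty n$ is bounded. In this step, constants may depend on $B$ and $R$, but not on $t_1$. Let
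$$\Pi=\{t\geq t_1,\ -R\leq t-r\leq B\}.$$
By Cauchy--Schwarz, $|\psi|\leq\eps+Ct_1^{-1/2}$ on $\Pi\cap\{t=t_1\}$.

Assume that $|\psi|\leq1$ on $\Pi\cap\{t\leq T\}$. By \eqref{char}, on this set
$$|w_r-w_t|\leq|G_1(t-r)|+Ct_1^{-1/2},$$
where $G_1(\eta)=(w_r-w_t)(t_1,t_1-\eta)$ satisfies $\|G_1\|_{L^2}\leq C$. We integrate along $(t-s,r+s)$ until we reach $\{t=t_1\}$ or $\{r=t+R\}$, which happens for some $s\leq(B+R)/2$. This gives $|\psi|\leq\eps+Ct_1^{-1/2}\leq2\eps$ on $\Pi\cap\{t\leq T\}$, if $t_1$ is large. By continuity in $T$, $|\psi|\leq2\eps$ on all of $\Pi$.

\medskip\noindent\textbf{Step 3.} By \eqref{strip}, $h=O(r^{-3/2})$ for large $t$ and $r\geq t-B$. Letting $S\to\infty$ in \eqref{char} gives the convergence and \eqref{field}. By \eqref{liminf}, $G\in L^2(\RR)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:selfsimilar}]
Let $K=1/\lambda$ and $0<\eps\leq\eps_K$.

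\medskip\noindent\textbf{Case (G).} Choose $B>0$ with $\|G\|_{L^2(B,\infty)}\leq\eps$. By \eqref{strip} and \eqref{far}, there is $r_0$ such that $|\psi|\leq\eps$ on $\{r\geq r_0,\ 0\leq t\leq r+B\}$. We apply Lemma \ref{L:inward} to $u(\cdot+B)$, with $t_0=\infty$ and arbitrary $\eta_0$. The boundedness of $\psi$ on $\Omega$ follows from \eqref{strip}. We obtain $|\psi|\leq C_K\eps$ on $\{r\geq r_0,\ 0\leq t\leq Kr\}$.

By the same lemma and by \eqref{char}, for $t$ close to $t_*$ and $\lambda t\leq r\leq t/2$,
\begin{equation}\label{bothways}
\begin{aligned}
|(w_r-w_t)(t,r)|&\leq|G(t-r)|+C_K\eps r^{-1/2},\\
|(w_r+w_t)(t,r)|&\leq|(w_r+w_t)(0,t+r)|+C_K\eps r^{-1/2}.
\end{aligned}
\end{equation}
The first terms on the right tend to $0$ in $L^2(\lambda t,t/2)$ as $t\to t_*$. Since $\eps$ is arbitrary, \eqref{ss1} follows. We have also shown that $\sup_{r\geq t/2}|\psi|\to0$, so \eqref{ss2} follows from \eqref{coercive}.

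\medskip\noindent\textbf{Case (B).} We first identify $u$ outside the cone. Let $t_j\to0$ be such that $\int_{t_j}^\infty n(t_j)$ is bounded. Fix $\rho>0$, and for $0<t\leq t_j\leq\rho$ set
$$X(t)^2=\int_{\rho+t_j-t}^\infty\Big(r\psi_t^2+r\psi_r^2+a^2\frac{\psi^2}r\Big)dr.$$
The linear energy inequality and \eqref{sobolev} give $X(t)\leq X(t_j)+C\rho^{-1}\int_t^{t_j}X^p$. Taking $j$ large, we deduce that
$$\limsup_{t\to0}\int_{2\rho}^\infty n(t)\leq C_1,$$
with $C_1$ independent of $\rho$. It follows that $(1-\phi(r/2\rho))u$ solves a linear wave equation whose right-hand side is bounded in $L^2(\RR^N)$ near $t=0$. Its Cauchy data therefore converge in $\HH$ as $t\to0$.

As $\rho$ is arbitrary, this defines data at $t=0$ with $\int_0^\infty n\leq C_1$, hence an element of $\HH$. Let $v$ be the solution of \eqref{NLW} with these data. By uniqueness for \eqref{eqw}, $u=v$ for $r\geq t$ and small $t$. We extend $u$ to $t=0$ by $v$. Since $\vec v$ is continuous in $\HH$, the integral $\int_t^\infty(n+|e|)$ is bounded for small $t$, and $\psi(t,r)\to0$ as $(t,r)\to(0,0)$ with $r\geq t$.

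Choose $t_0$ such that $|\psi|\leq\eps$ for $0\leq t\leq r\leq t_0$. Let $G(\eta)=(w_r-w_t)(t_0,t_0-\eta)$, and choose $\eta_0<t_0$ with $\|G\|_{L^2(0,\eta_0)}\leq\eps$. By \eqref{char}, Lemma \ref{L:inward} applies for every $r_0\in(0,t_0)$, the set $\Omega$ being compact. Thus $|\psi|\leq C_K\eps$ near the origin in $\{0\leq t\leq Kr\}$. We again obtain \eqref{bothways}, and hence \eqref{ss1}. Finally, \eqref{ss2} follows from \eqref{coercive} on $[t/2,t]$ and from the bound on $\int_t^\infty(n+|e|)$.
\end{proof}

\subsection{Compactness of rescaled solutions}

Let $\Lambda=5N$ and $\theta=\frac1{2(\Lambda+1)}$. The next proposition assumes no bound on the norm near $r=0$.

\begin{proposition}\label{P:compact}
Let $u_j$ be radial solutions of \eqref{NLW} on $[-L_j,L_j]$, with $L_j\to\infty$, and let
$$\Gamma_j=\{|t|\leq L_j,\ 3+\theta|t|\leq r\leq L_j\}.$$
Assume that, for some positive constants $M$, $c_*$ and $C_*$,
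\begin{gather}
\label{H1}|\psi_j|\leq M\quad\text{on }\Gamma_j,\\
\label{H2}\lim_{j\to\infty}\ \sup_{|t|\leq L_j}\int_{L_j/2}^{L_j}n_j(t)=0,\\
\label{H3}\int_0^Re_j(t)+c_*\int_R^\infty n_j(t)\leq C_*\quad\text{for all }(t,R)\in\Gamma_j.
\end{gather}
Then a subsequence of $(\psi_j,\pa_t\psi_j)(0)$ converges in $(H^1_{\rm loc}\times L^2_{\rm loc})(0,\infty)$, either to $(0,0)$ or to $(\pm r^aW_{(\lambda)},0)$ for some $\lambda>0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Bounds.} We use \eqref{char} with $S=L_j/2$. For $|t|\leq L_j/2$ and $0<r\leq L_j/2$,
\begin{equation}\label{almostNR}
(\pa_r\mp\pa_t)w_j(t,r)=\int_0^{L_j/2}h_j(t\pm s,r+s)\,ds+g_j^\pm(t,r),
\end{equation}
where $\sup_t\|g_j^\pm(t)\|_{L^2(0,L_j/2)}\to0$ by \eqref{H2}. If in addition $(t,r)\in\Gamma_j$, the path of integration lies in $\Gamma_j$, and the integral is $O(r^{-1/2})$ by \eqref{H1}. Hence there is $A$ such that
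$$\int_R^{2R}n_j(t)\leq A\qquad\text{whenever }(t,R)\in\Gamma_j,\ |t|\leq L_j/2,\ R\leq L_j/4.$$

Fix $R\geq6$. By the choice of $\theta$, for large $j$ this bound holds for all $|t|\leq(\Lambda+1)R$. Lemma \ref{L:concavity} then gives $\int_0^Re_j(t)\geq-C$ for $|t|\leq R$. Combining this with \eqref{H3}, we get
$$\Big|\int_0^Re_j(t)\Big|+\int_R^\infty n_j(t)\leq C\qquad\text{for }|t|\leq R.$$
The second estimate of Lemma \ref{L:concavity} now yields
\begin{equation}\label{average}
\limsup_{j\to\infty}\int_{-R}^R\int_0^\infty n_j\leq CR,
\end{equation}
with $C$ independent of $R\geq6$.

\medskip\noindent\textbf{Step 2.} \emph{Convergence.} By \eqref{average}, $\psi_j$ is bounded in $H^1_{\rm loc}(\RR\times(0,\infty))$. After extraction, it converges to some $\psi$ weakly in this space, almost everywhere, and in $L^{2p}_{\rm loc}$. So $h_j\to h$ in $L^2_{\rm loc}$, and $|\psi|\leq M$ for $r\geq3+\theta|t|$.

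Let $(t,r)$ range in a compact set. For large $S$, the part $s\geq S$ of the integral in \eqref{almostNR} is $O(S^{-1/2})$, by \eqref{H1}. The part $s\leq S$ converges in $L^2_r$, uniformly in $t$. Therefore the derivatives of $w_j$ converge locally in $L^\infty_tL^2_r$. It follows that
\begin{equation}\label{strong}
(\psi_j,\pa_t\psi_j)\to(\psi,\psi_t)\quad\text{in }(H^1_{\rm loc}\times L^2_{\rm loc})(0,\infty),\text{ locally uniformly in }t,
\end{equation}
and that $\psi$ satisfies \eqref{NR}. In particular $\psi$ is continuous. The right-hand side of \eqref{NR} is then continuous, so $\psi\in C^1$. This proves (N1). Property (N2) follows from \eqref{average}.

\medskip\noindent\textbf{Step 3.} \emph{Monotonicity.} Fix $R\in\RR$ and a compact interval of times in $(-R,\infty)$. For large $\rho$, define $\LL_R^\rho$ like $\LL_R$, with the subtracted term $e$ replaced by $\phi(r/\rho)e$. By \eqref{mono} and \eqref{laws}, each $u_j$ satisfies
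$$(\LL_R^\rho)'=-\DD_R+\BB_R+\frac1\rho\int\phi'\Big(\frac r\rho\Big)m.$$
As $j\to\infty$, the last two terms converge by \eqref{strong}. The function $\LL_R^\rho$ converges in $L^1_t$: we use \eqref{strong} away from $r=0$, and \eqref{nearaxis}, \eqref{average} and Lemma \ref{L:axis} near $r=0$. By Fatou's lemma applied to $\DD_R$, the limit $\psi$ satisfies the same relation with $\leq$, in the sense of distributions. We now let $\rho\to\infty$, using (N1) and (N2). The same argument applies to $\check\psi$, so (N3) holds.

Thus $\psi$ is a non-radiative state. The conclusion follows from Proposition \ref{P:liouville} and \eqref{strong}.
\end{proof}

\subsection{Choice of the scale and end of the proof}

For $\psi=r^aW$, the first integral gives $e=r\psi_r^2$. The ratio $\int_r^{2r}e\big/\int_r^{2r}n$ is therefore positive and continuous in $r$, and it tends to $a^2/(a^2+1)$ as $r\to0$ and as $r\to\infty$. Fix $c_*\in(0,1/4]$ smaller than its infimum, and let $M=1+\sup_rr^aW$.

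\begin{definition}
A point $(t,r)$ is \emph{good} for a solution if
$$|\psi(t,r)|\leq M\qquad\text{and}\qquad\int_r^{2r}(e-c_*n)(t)\geq0.$$
Otherwise it is \emph{bad}.
\end{definition}

This notion is invariant under scaling. By \eqref{coercive}, $(t,r)$ is good whenever $|\psi(t,\cdot)|\leq\delta_0$ on $[r,2r]$. We return to the solution $u$ of situation (G) or (B).

\begin{lemma}\label{L:good}
There is $C_*$ with the following property. If $t$ is close to $t_*$, $0<R\leq t/8$, and all the points $(t,r)$ with $R\leq r\leq t/4$ are good, then
$$\int_0^Re(t)+c_*\int_R^\infty n(t)\leq C_*.$$
\end{lemma}

\begin{proof}
We integrate the inequality $\int_r^{2r}(e-c_*n)\geq0$ against $dr/(r\log2)$ over $[R,t/4]$. This gives $\int_R^{t/2}\omega\,(e-c_*n)\geq0$, where $0\leq\omega\leq1$ and $\omega=1$ on $[2R,t/4]$.

By assumption, and by \eqref{ss1} and \eqref{sobolev}, $|\psi|\leq M$ on $[R,t/2]$. So $e-c_*n\geq-C/r$ there. Since $1-\omega$ is supported in two dyadic intervals, we get $\int_R^{t/2}(e-c_*n)\geq-C$. With \eqref{ss2}, this gives $\int_R^\infty(e-c_*n)\geq-C$. We conclude by conservation of $\int_0^\infty e$.
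\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The three cases are mutually exclusive, since (2) implies \eqref{bounded}. It remains to prove \eqref{goal}. We claim that for $t$ close to $t_*$, all the points $(t,r)$ with $r\leq t/4$ are good. Letting $R\to0$ in Lemma \ref{L:good} then gives \eqref{goal}.

Suppose instead that there are bad points $(t_j,r_j)$ with $t_j\to t_*$ and $r_j\leq t_j/4$. Let $\mathcal A_j$ be the set of bad points $(t,r)$ with $|t-t_j|\leq t_j/2$ and $r\leq t/4$. By \eqref{ss1} and \eqref{sobolev}, $\sup_{\mathcal A_j}r=o(t_j)$. Choose $(s_j,\rho_j)\in\mathcal A_j$ such that
$$\rho_j-\theta|s_j-t_j|\geq\frac12\sup_{(t,r)\in\mathcal A_j}\big(r-\theta|t-t_j|\big)>0.$$
Then $\rho_j=o(t_j)$ and $|s_j-t_j|\leq\rho_j/\theta=o(t_j)$. Moreover, every $(t,r)\in\mathcal A_j$ satisfies
\begin{equation}\label{outermost}
r\leq\theta|t-t_j|+2\rho_j-2\theta|s_j-t_j|\leq2\rho_j+\theta|t-s_j|.
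\end{equation}

Define
$$\psi_j(t,r)=\psi(s_j+\rho_jt,\rho_jr),\qquad L_j=\frac{s_j}{8\rho_j}\longrightarrow\infty.$$
By \eqref{outermost}, for large $j$, all the points with $|t-s_j|\leq s_j/8$ and $3\rho_j+\theta|t-s_j|\leq r\leq t/4$ are good for $u$. This gives \eqref{H1} and, by Lemma \ref{L:good}, also \eqref{H3}. Hypothesis \eqref{H2} follows from \eqref{ss1} with $\lambda=1/18$. So Proposition \ref{P:compact} applies, and we pass to the subsequence it provides.

If the limit is zero, then $|\psi_j(0,\cdot)|\leq\delta_0$ on $[1,2]$ for large $j$. If the limit is $(\pm r^aW_{(\lambda)},0)$, it satisfies both conditions of goodness at $(0,1)$ with strict inequality, and these conditions involve quantities that are continuous on $(H^1\times L^2)(1,2)$. In both cases, $(0,1)$ is good for $\psi_j$ when $j$ is large. This contradicts the fact that $(s_j,\rho_j)$ is bad.
\end{proof}

\subsection{Proof of the rigidity theorem}

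\begin{proof}[Proof of Theorem \ref{T:rigidity}]
By \eqref{goal}, applied in both time directions, $\vec u$ is bounded in $\HH$ on $\RR$. Hence $\psi$ is bounded and (N2) holds. Property (N3) follows from \eqref{mono}.

Let $G_+$ and $G_-$ be the functions given by Lemma \ref{L:radiation} for $u(t)$ and $u(-t)$. If both vanish, then \eqref{field} and \eqref{char} give \eqref{NR}. The right-hand side of \eqref{NR} is continuous, so $\psi$ is $C^1$ and is a non-radiative state. By Proposition \ref{P:liouville}, $u$ is stationary, contrary to the assumption.

Reversing time if necessary, we may thus assume that $\|G_+\|_{L^2(-B,B)}>0$ for some $B>0$. Then $\liminf_{t\to\infty}\int_{t-B}^\infty n(t)>0$. By \eqref{sobolev}, the conclusion holds with $t_0$ large and $R_0=t_0-B$.
\end{proof}

\appendix

\section{Study of a differential inequality}

The following is a local and quantitative form of Levine's argument \cite{Le}. Recall that $\Lambda=5N$.

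\begin{lemma}\label{L:concavity}
Let $u$ be a radial solution of \eqref{NLW} on $[t_1-\Lambda R,t_1+\Lambda R]$, with $\int_R^{2R}n(t)\leq A$ on this interval. Let $E_1=\int_0^Re(t_1)$. Then
$$E_1\geq-C_A\qquad\text{and}\qquad\int_{t_1-R}^{t_1+R}\int_0^Rn\leq C_A(1+|E_1|)R,$$
where $C_A$ depends only on $A$ and $N$.
\end{lemma}

\begin{proof}
We may assume that $t_1=0$ and $R=1$. By \eqref{laws} and \eqref{sobolev}, $\big|\int\phi\,e(t)-E_1\big|\leq C_A$ for $|t|\leq\Lambda$. Let $y(t)=\int\phi\,r\psi^2$. By \eqref{virial},
\begin{equation}\label{convex}
y''\geq\int\phi\,q-H,\qquad H:=2(p+1)E_1+C_A.
\end{equation}
We have $(y')^2\leq4y\int\phi\,r\psi_t^2$ and $y\leq4\int\phi\,\psi^2/r$. So, where $y>0$,
$$y''\geq(1+\alpha)\frac{(y')^2}y+\alpha y-H.$$

We claim that $y\leq2\max(H,0)/\alpha$ on $[-2,2]$. Suppose that this fails at some $t_2\in[-2,2]$. Reversing time if necessary, assume that $y'(t_2)\geq0$. Since $y''>0$ wherever $y>2\max(H,0)/\alpha$, the function $y$ is nondecreasing on $[t_2,\Lambda]$. On that interval, the positive function $z=y^{-\alpha}$ satisfies $z''\leq-\frac{\alpha^2}2z$. By Sturm comparison, the interval has length at most $\pi\sqrt2/\alpha<5(N-2)$. This contradicts $\Lambda-t_2\geq5N-2$, and proves the claim.

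If $H<0$, the claim gives $y=0$ on $[-2,2]$, which contradicts \eqref{convex}. So $H\geq0$, which is the first estimate. For the second, we integrate \eqref{convex} against $\phi(|t|)$, integrate by parts twice, and use $0\leq y\leq2H/\alpha$ and $q\geq4\alpha n$.
\end{proof}

\section{Two elementary estimates}

\begin{lemma}\label{L:axis}
Let $\psi\in H^1_{\rm loc}((-R,R)\times(0,R))$ satisfy $\int_{-R}^R\int_0^Rn\leq AR$. Then, for $0<\delta\leq1$,
$$\int_{-R}^R\int_0^{\delta R}\Big(\frac{r^2}{R^2}|e|+\frac rR|m|\Big)\leq C_A\delta^{2/3}R.$$
\end{lemma}

\begin{proof}
By scaling, take $R=1$. The integrand is $O(\delta n+r|\psi|^{p+1})$. View $\psi(t,|y|)$ as a function on the cylinder $\{|t|<1,\ y\in\RR^2,\ |y|<1\}\subset\RR^3$. Its $H^1$ norm is $O(A^{1/2})$, and hence so is its $L^6$ norm. Since $p+1\leq4$ and the set $\{|y|<\delta\}$ has volume $O(\delta^2)$, H\"older's inequality gives the result.
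\end{proof}

\begin{lemma}\label{L:gronwall}
Let $\mu\geq0$ be bounded and measurable on $[1,K]$, with $\mu(z)\leq\eps+C\int_1^z(\mu+\mu^p)$ for all $z$. If $\eps\exp(2CK)<1$, then $\mu\leq\eps\exp(2CK)$.
\end{lemma}

\begin{proof}
The right-hand side $Y(z)$ of the assumed inequality is Lipschitz, $Y(1)=\eps$, and $Y'\leq2CY$ as long as $Y\leq1$.
\end{proof}

\end{document}
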